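\documentclass[10pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathcal C}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\K}{\mathcal K}
\newcommand{\PP}{\mathcal P}
\newcommand{\NN}{\mathcal N}
\newcommand{\bH}{\boldsymbol H}
\newcommand{\bV}{\boldsymbol V}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\title{Exact boundary controllability of semilinear wave equations\\ under the optimal growth condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the equation $y_{tt}-\Delta y+f(y)=0$ in a bounded domain of $\R^d$ is exactly controllable from the boundary for every continuous $f$ such that $f(r)=O(|r|\ln^2|r|)$ at infinity. The control time and support are those of the multiplier method, the data are arbitrary in $L^2\times H^{-1}$, and no smallness is assumed. For $d\ge2$, the best exponent of the logarithm known so far was $3/2$; the exponent $2$ is optimal. More precisely, we characterize the admissible growth rates by an Osgood condition. For $d\geq 2$, we also control the defocusing nonlinearities $|r|^{\alpha-1}r$, $1<\alpha<1+2/d$, in a time independent of the finite energy data. The proof uses the nonlinearity to turn high frequency waves into interior sources, which are localized by a Besicovitch type construction.
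\end{abstract}

\textbf{AMS Classifications:} 35L71, 93B05.

\textbf{Keywords:} Semilinear wave equation, Exact boundary controllability, Osgood condition, Geometric optics, Besicovitch sets.

\section{Introduction and main results}

Throughout the paper, $\Omega\subset\R^d$ is a bounded domain with $\C^2$ boundary and outward unit normal $\nu$. We write $Q:=\Omega\times(0,T)$, $\Sigma:=\partial\Omega\times(0,T)$ and $L:=\partial_t^2-\Delta$. Given $f\in\C^0(\R)$ and $\Gamma_0\subset\partial\Omega$, we study the system
\begin{equation}\label{main}
Ly+f(y)=0\text{ in }Q,\qquad y=v1_{\Gamma_0}\text{ on }\Sigma,\qquad (y,y_t)(\cdot,0)=(u_0,u_1)\text{ in }\Omega .
\end{equation}
The states belong to $\bH:=L^2(\Omega)\times H^{-1}(\Omega)$ or to $\bV:=H^1_0(\Omega)\times L^2(\Omega)$, and we set
\begin{gather*}
\Y_0:=\C^0([0,T];L^2(\Omega))\cap\C^1([0,T];H^{-1}(\Omega)),\qquad
\Y_1:=\C^0([0,T];H^1(\Omega))\cap\C^1([0,T];L^2(\Omega)),\\
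\mathcal U:=H^1(0,T;L^2(\partial\Omega))\cap\C^0([0,T];H^{1/2}(\partial\Omega)).
\end{gather*}
We say that $v\in L^2(\Sigma)$ steers $(u_0,u_1)$ to $(z_0,z_1)$ if \eqref{main} has a solution $y\in\Y_0$, in the sense of transposition, with $(y,y_t)(\cdot,T)=(z_0,z_1)$. We work under the multiplier condition of the linear theory \cite{Lions}, in the form used in \cite{CLM}: for some $x_0\notin\overline\Omega$,
\begin{equation}\label{geom}
\dist(\Gamma_1,\partial\Omega\setminus\Gamma_0)>0\ \text{ with }\ \Gamma_1:=\{x\in\partial\Omega:(x-x_0)\cdot\nu(x)>0\},\qquad T>2\max_{\overline\Omega}|x-x_0| .
\end{equation}

Globally Lipschitz nonlinearities were treated in \cite{Zuazua91,LT}. In one space dimension, Zuazua \cite{Zuazua93} reached the growth $\beta|r|\ln^p|r|$ with $p=2$ and $\beta$ small, and showed that blow-up can prevent controllability when $p>2$. Cannarsa, Komornik and Loreti \cite{CKL1,CKL2} then allowed iterated logarithms. These works exchange the roles of $x$ and $t$, which is possible only for $d=1$. For $d\ge2$ and distributed controls, the exponent $p=1/2$ was obtained in \cite{LiZhang,FYZ}, and every $p<3/2$ in \cite[Theorem 4.5]{FLZ}. The closest result to ours is due to Claret, Lemoine and M\"unch \cite[Theorem 1]{CLM}. Under \eqref{geom}, for continuous $f$ with $|f(r)|\le\alpha_1+|r|(\alpha_2+\beta\ln_+^p|r|)$ and $\beta$ small, they prove exact controllability in $\bH$ with controls in $L^2(\Sigma)$ if $p<3/2$, and in $\bV$ with controls in $\mathcal U$ and trajectories in $\Y_1$ if $p=3/2$.

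The exponent $3/2$ comes from the bound $\exp(C\|a\|_\infty^{2/3})$ for the cost of controlling $L+a$. This bound is sharp, at least for systems in even dimensions \cite{DZZ}. To our knowledge, the range $3/2<p\le2$ has remained open for $d\ge2$. We close this gap and remove the smallness of $\beta$.

Let $\mu:[0,\infty)\to[1,\infty)$ be continuous and nondecreasing, with $\mu(r)=O(r^\eps)$ at infinity for every $\eps>0$. We consider the growth condition
\begin{equation}\tag{$\mathbf H_\mu$}\label{H}
|f(r)|\le(1+|r|)\,\mu(|r|)^2\qquad\forall r\in\R
\end{equation}
and the Osgood condition
\begin{equation}\tag{$\mathbf O$}\label{O}
\int_1^\infty\frac{dr}{r\mu(r)}=+\infty .
\end{equation}

\begin{theorem}\label{th1}
Let $d\ge1$ and assume \eqref{geom}.
\begin{itemize}
\item Assume \eqref{O} and let $f\in\C^0(\R)$ satisfy \eqref{H}. Then every $(u_0,u_1)\in\bH$ can be steered to every $(z_0,z_1)\in\bH$ by a control in $L^2(\Sigma)$.
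\item If moreover both states belong to $\bV$, the state-control pair can be chosen in $\Y_1\times\mathcal U$.
\item If \eqref{O} fails, there exist $f\in\C^1(\R)$ satisfying \eqref{H} and $u_0,u_1\in\C_c^\infty(\Omega)$ such that \eqref{main} has no solution in $\Y_0$, whatever the control $v\in L^2(\Sigma)$.
\end{itemize}
\end{theorem}

The choice $\mu(r)=C\ln(e+r)$ covers every continuous $f$ with
\[
\limsup_{|r|\to\infty}\frac{|f(r)|}{|r|\ln^2|r|}<\infty .
\]
Growth like $|r|\ln^2|r|\,(\ln\ln|r|)^2$ is also allowed. The third item is the obstruction of \cite{Zuazua93,CKL1}; we include its short proof in our class of solutions.

For $d\geq2$, the method also applies to a class of nonlinearities of power growth, as long as the uncontrolled solutions do not blow up.

\begin{theorem}\label{th2}
Let $d\ge2$ and assume \eqref{geom}. Let $f\in\C^1(\R)$ satisfy $|f'(r)|\le C(1+|r|)^{\alpha-1}$ with $1<\alpha<1+2/d$, and assume that $f$ has neither an affine majorant nor an affine minorant on $\R$. Let $(u_0,u_1),(z_0,z_1)\in\bV$. Assume that the equation with $v=0$ has a solution on $[0,T/2]$ with initial state $(u_0,u_1)$ and a solution on $[T/2,T]$ with final state $(z_0,z_1)$, both continuous with values in $L^2(\Omega)$. Then $(u_0,u_1)$ can be steered to $(z_0,z_1)$ by a control in $L^2(\Sigma)$.

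In particular, for $f(r)=|r|^{\alpha-1}r$, any two states of $\bV$ can be joined in time $T$.
\end{theorem}

The results that we know for defocusing powers allow larger exponents, but they need a time depending on the size of the data \cite{DLZ,JL} or small low frequencies \cite{DL}. Our proofs give no estimate of the cost of the control. They also give no convergent algorithm, so we do not extend the constructive statement in the second item of \cite[Theorem 1]{CLM}.

The idea is to use $f$ as a means of control. If $k$ is a rapidly oscillating wave, the weak limit of $f(y+k)-f(y)$ acts as a source term. A wave cannot be confined to a small region in the $L^2$ sense. For $d\ge2$, however, it can be confined in $L^m$, $m<2$, by using tubes of rays which are disjoint in that region and overlap heavily elsewhere. This is enough, because $f$ is subquadratic. We glue a forward and a backward solution near $t=T/2$ and cancel the gluing error by such sources. Cutting off the waves creates a new and much larger error, but it lies higher with respect to a pseudoconvex function, by an amount independent of its size. After finitely many steps, the error has left $Q$.

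Several ingredients are borrowed. Using the nonlinearity along large auxiliary trajectories is the principle of Coron's return method \cite{Coron} and of the method of Agrachev and Sarychev \cite{AS}. Passing from an inequality to an equation by adding oscillations is the principle of convex integration \cite{DS}, recently applied to non-uniqueness for semilinear waves in \cite{QZ}. Placing waves on a Besicovitch family of tubes goes back to Fefferman \cite{Fefferman}, and our family is a variant of the dyadic Perron tree in \cite{Keich}. The waves are those of geometric optics \cite{Lax}.

\paragraph{Outline -} Section \ref{sec:lin} contains the linear tools: a control operator, and Proposition \ref{osc} on localized oscillations, which is proved in Appendix \ref{app}. In Section \ref{sec:proof}, we first remove an interior error approximately (Proposition \ref{approx}), then reach the target exactly by the Schauder theorem (Proposition \ref{fix}), and finally deduce both theorems.

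The letter $C$ stands for constants that are independent of the parameters being sent to a limit.

\section{Results for the linear wave equation}\label{sec:lin}

In both theorems, $|f(r)|\le C(1+|r|)^\alpha$ for some $1<\alpha<\min(2,1+2/d)$. We fix such an $\alpha$, and then $q$ and $m$ with
\[
\frac\alpha2<\frac1q<\min\Big(1,\frac12+\frac1d\Big),\qquad m:=\alpha q\in(1,2).
\]
Thus $y\mapsto f(y)$ is continuous from $L^m(Q)$ to $L^q(Q)$. Let $A$ be $-\Delta$ with Dirichlet conditions, and set $D^s:=D(A^{s/2})$ and $\bH^s:=D^s\times D^{s-1}$, so that $\bH^0=\bH$ and $\bH^1=\bV$. By the Sobolev embedding, we can fix $\sigma\in(0,1/2)$ with $L^q(\Omega)\hookrightarrow D^{2\sigma-1}$. We also set
\[
\X:=\C^0([0,T];L^2(\Omega)),\qquad \Gamma_*:=\partial\Omega\setminus\Gamma_1 .
\]

\subsection{A control operator}

We use the following result, which is the case $B=0$ of \cite[Propositions 2 and 3]{CLM} after reversing time.

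\begin{prop}\label{hum}
Assume \eqref{geom}. There is a linear map $(z_0,z_1)\mapsto(y,v)$, bounded from $\bH$ to $\Y_0\times L^2(\Sigma)$ and from $\bV$ to $\Y_1\times\mathcal U$, such that $Ly=0$ in $Q$, $y=v=v1_{\Gamma_0}$ on $\Sigma$, $(y,y_t)(0)=(0,0)$ and $(y,y_t)(T)=(z_0,z_1)$.
\end{prop}

We write $y=\Lambda(z_0,z_1)$. For $B\in L^1(0,T;D^{\sigma-1})$, we define
\begin{gather*}
SB(t):=\int_0^tA^{-1/2}\sin\big((t-s)A^{1/2}\big)B(s)\,ds,\qquad \K B:=SB-\Lambda\big(SB(T),(SB)_t(T)\big),\\
|B|_*:=\max_{t\in[0,T]}\|(SB,(SB)_t)(t)\|_{\bH^\sigma}.
\end{gather*}
Then $L\K B=B$, the initial and final states of $\K B$ vanish, and its boundary value vanishes outside $\Gamma_0$. Moreover $|B|_*\le C\|B\|_{L^1(0,T;D^{\sigma-1})}\le C\|B\|_{L^q(Q)}$.

The space $\PP$ of \emph{admissible perturbations} consists of the functions $k\in\Y_1$ such that $Lk\in L^2(Q)$, $k=k_t=0$ at $t=0$ and $t=T$, and $k_{|\Sigma}$ belongs to $\mathcal U$ and vanishes outside $\Gamma_0$. Its norm is $\|k\|_{\Y_1}+\|Lk\|_{L^2(Q)}+\|k_{|\Sigma}\|_{\mathcal U}$. It contains every $k\in\C^2(\overline Q)$ that vanishes on $\Gamma_*\times(0,T)$ and near $t=0$ and $t=T$.

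\begin{lemma}\label{lemK}
\begin{enumerate}[label=(\roman*)]
\item The set $\{\K B:|B|_*\le1\}$ is bounded in $L^\infty(0,T;H^\sigma(\Omega))$ and relatively compact in $\X$.
\item If $B_n\rightharpoonup0$ in $L^q(Q)$, then $|B_n|_*\to0$.
\item $\K$ maps $L^2(Q)$ into $\PP$. If $\varphi\in H^1_0(0,T;L^2(\Omega))$, then $\|\K\varphi_t\|_\X\le C\|\varphi\|_{L^2(Q)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By interpolation at each fixed time, $\Lambda$ is bounded from $\bH^\sigma$ to $L^\infty(0,T;H^\sigma(\Omega))$. The set is therefore bounded in this space and in $\Y_0$, and compactness follows from \cite[Corollary 4]{Simon}.

(ii) Let $U(t)$ be the wave group, which is unitary on each $\bH^s$. The map $B\mapsto\int_0^{\cdot}U(-s)(0,B(s))\,ds$ is bounded from $L^q(Q)$ to $\C^{0,1-1/q}([0,T];\bH^{2\sigma})$. By the Ascoli theorem, it is compact with values in $\C^0([0,T];\bH^\sigma)$.

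(iii) The first claim follows from Proposition \ref{hum}. Integrating by parts, $S\varphi_t(t)=\int_0^t\cos((t-s)A^{1/2})\varphi(s)\,ds$. Since $\varphi(T)=0$, the norm of $S\varphi_t$ in $\X$ and the norm of its final state in $\bH$ are at most $C\|\varphi\|_{L^2(Q)}$.
\end{proof}

\subsection{Localized oscillations}

Let $\mathsf d\in\C^2_c(\R^d)$ be positive in $\Omega$, with $\mathsf d=0$ and $\nabla\mathsf d=-\nu$ on $\partial\Omega$. Fix $\beta\in(0,1)$ such that $\beta T^2>4\max_{\overline\Omega}|x-x_0|^2$, and set
\[
\phi(x,t):=|x-x_0|^2+\eps_0\mathsf d(x)-\beta(t-T/2)^2,\qquad Q_c:=\{(x,t)\in Q:\phi(x,t)>c\}.
\]
Let $I=[T_1,T_2]$ be the interval with center $T/2$ and length $\dist(x_0,\Omega)$. We fix $\eps_0>0$ so small that
\begin{gather}
\phi<0\text{ on }\overline\Omega\times\{0,T\},\qquad\phi>0\text{ on }\overline\Omega\times I,\label{phi1}\\
|\phi_t|<|\nabla\phi|\text{ on }\overline Q\cap\{\phi\ge0\},\qquad\partial_\nu\phi<0\text{ on }\Gamma_*\times[0,T],\label{phi2}\\
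\frac{d^2}{ds^2}\phi(x+s\omega,t+s)\ge1-\beta\quad\text{for all }(x,t)\in\R^{d+1},\ |\omega|=1.\label{phi3}
\end{gather}
For \eqref{phi2}, note that $\phi_t^2\le4\beta(|x-x_0|^2+\eps_0\mathsf d)$ where $\phi\ge0$, and that $\partial_\nu\phi=2(x-x_0)\cdot\nu-\eps_0$.

The next proposition is the main tool of the paper. Functions on $Q_c$ are extended by zero to $Q$.

\begin{prop}\label{osc}
Let $d\ge2$. There exists $\delta>0$ with the following property. For all $c\ge0$ and $j_0\in\mathbb N^\star$, there are measurable functions $\vartheta_n:Q\to\R$ and bounded linear maps $W_{n,j}:L^2(Q_c;\mathbb C)\to\PP+\ii\PP$, for $n\ge1$ and $1\le j\le j_0$, such that:
\begin{enumerate}[label=(\roman*)]
\item $LW_{n,j}a=0$ outside $Q_{c+\delta}$, for every $a$;
\item $\|W_{n,j}a-ae^{\ii j\vartheta_n}\|_{L^m(Q)}\to0$ as $n\to\infty$, uniformly for $a$ in compact subsets of $L^2(Q_c;\mathbb C)$;
\item $e^{\ii j\vartheta_n}\rightharpoonup0$ in $L^2(Q_c)$ as $n\to\infty$, for every $j\in\mathbb Z\setminus\{0\}$.
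\end{enumerate}
\end{prop}

\section{Proof of Theorems \ref{th1} and \ref{th2}}\label{sec:proof}

In view of the fixed point argument, our constructions must depend continuously on a parameter $\xi$ in a compact metric space $P$. We usually omit $\xi$. All inequalities and support conditions are meant for every $\xi\in P$. We set
\[
\NN_w(k):=Lk+f(w+k)-f(w),\qquad\text{so that}\qquad\NN_w(k_1+k_2)=\NN_w(k_1)+\NN_{w+k_1}(k_2).
\]

\subsection{Sources produced by oscillations}

\begin{lemma}\label{source}
Let $d\ge2$ and assume that $f$ has no affine majorant. Let $c\ge0$, $w\in\C^0(P;L^2(Q))$ and $g\in\C^0(P;L^q(Q))$, with $g\ge0$ and $g=0$ outside $Q_c$. For every $\eps>0$, there exists $k\in\C^0(P;\PP)$ such that
\[
Lk=0\text{ outside }Q_{c+\delta},\qquad|f(w+k)-f(w)-g|_*\le\eps .
\]
The same holds for $g\le0$ if $f$ has no affine minorant.
\end{lemma}

\begin{proof}
The last claim follows from the first one applied to $r\mapsto-f(-r)$. Since $P$ is compact, there is $M>0$ such that
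\begin{equation}\label{trunc}
\|g1_{\{|w|>M\}\cup\{g>M\}}\|_{L^q(Q)}\le\eps .
\end{equation}

\emph{The profile.} Let $\langle\cdot\rangle$ denote the mean over $\mathbb T:=\R/2\pi\mathbb Z$. For each $\bar a\in\R$, there are $a_1<\bar a<a_2$ such that the chord of $f$ over $[a_1,a_2]$ takes at $\bar a$ a value larger than $\bar f:=f(\bar a)+M$. Otherwise
\[
\sup_{a_2>\bar a}\frac{f(a_2)-\bar f}{a_2-\bar a}\le\inf_{a_1<\bar a}\frac{f(a_1)-\bar f}{a_1-\bar a},
\]
and a line through $(\bar a,\bar f)$ with slope between these numbers would be a majorant of $f$. Hence there is a step function $\Theta$ on $\mathbb T$, with values $a_1-\bar a$ and $a_2-\bar a$, such that $\langle\Theta\rangle=0$ and $\langle f(a+\Theta)\rangle-f(a)>M$ for $a$ near $\bar a$.

By compactness, we get finitely many such functions $\Theta_i$ and nonnegative $\chi_i\in\C_c^0(\R)$ such that $\chi:=\sum\chi_i\le1$, $\chi=1$ on $[-M,M]$, and
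\[
J_i(a):=\langle f(a+\Theta_i)\rangle-f(a)>M\quad\text{on the support of }\chi_i .
\]
For $a\in\R$ and $b\ge0$, set $l_i:=\chi_i(a)\min(b,M)/J_i(a)$, with $l_i=0$ when $\chi_i(a)=0$. Then $\sum l_i\le1$. Define $\Phi_0(\cdot;a,b)$ on $\mathbb T$ by placing rescaled copies of the $\Theta_i$ on consecutive arcs of lengths $2\pi l_i$, and $0$ on the remaining arc. We have
\[
\langle\Phi_0\rangle=0,\qquad\langle f(a+\Phi_0)\rangle-f(a)=\chi(a)\min(b,M).
\]
The functions $\Phi_0(\cdot;a,b)$ are uniformly bounded, and they vanish when $b\chi(a)=0$. As elements of $L^1(\mathbb T)$, they depend continuously on $(l_i)$, which lies in a compact simplex. Their Fej\'er means therefore converge in $L^1(\mathbb T)$ uniformly in $(a,b)$, and obey the same bound. A Fej\'er mean of high order is thus a function
\begin{equation}\label{profile}
\Phi(\vartheta;a,b)=\operatorname{Re}\sum_{j=1}^{j_0}c_j(a,b)e^{\ii j\vartheta}\quad\text{with}\quad\big|\langle f(a+\Phi)\rangle-f(a)-\chi(a)\min(b,M)\big|\le\eps ,
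\end{equation}
where the $c_j$ are bounded and continuous, and vanish when $b\chi(a)=0$.

\emph{The perturbation.} We have $c_j(w,g)\in\C^0(P;L^2(Q_c;\mathbb C))$. With Proposition \ref{osc}, we define
\[
k_n:=\operatorname{Re}\sum_{j=1}^{j_0}W_{n,j}\,c_j(w,g)\in\C^0(P;\PP).
\]
Then $Lk_n=0$ outside $Q_{c+\delta}$. Let $\xi_n\to\xi$ in $P$, and set
\[
y_n:=w(\xi_n)+k_n(\xi_n),\qquad\widetilde y_n:=w(\xi)+\Phi(\vartheta_n;w(\xi),g(\xi)).
\]
By Proposition \ref{osc}(ii), $y_n-\widetilde y_n\to0$ in $L^m(Q)$, while $|\widetilde y_n|\le|w(\xi)|+C$. Every subsequence has a further subsequence along which $y_n-\widetilde y_n$ tends to $0$ a.e.\ and is dominated in $L^m(Q)$. Since $m=\alpha q$, dominated convergence gives $f(y_n)-f(\widetilde y_n)\to0$ in $L^q(Q)$.

The function $\Psi(x,t,\vartheta):=f\big(w(\xi)+\Phi(\vartheta;w(\xi),g(\xi))\big)-f(w(\xi))$ is bounded, continuous in $\vartheta$, and zero for $(x,t)\notin Q_c$. Its Fej\'er means in $\vartheta$ converge to it in $L^2(Q;\C^0(\mathbb T))$. Applying Proposition \ref{osc}(iii) to these means, we find $\Psi(\cdot,\cdot,\vartheta_n)\rightharpoonup\langle\Psi\rangle$ in $L^2(Q)$. Consequently,
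\[
f(y_n)-f(w(\xi_n))-g(\xi_n)\rightharpoonup\langle\Psi\rangle-g(\xi)\quad\text{in }L^q(Q).
\]
By \eqref{trunc} and \eqref{profile}, the limit has norm at most $C\eps$. Lemma \ref{lemK}(ii) and the compactness of $P$ now give $\limsup_n\max_P|f(w+k_n)-f(w)-g|_*\le C\eps$, with $C$ independent of $\eps$.
\end{proof}

\subsection{Consequences of the Osgood condition}

For $h\ge0$, we set
\[
F(h):=(1+h)\mu(h)^2,\qquad G(h):=(2+h)\,\mu\big((2+h)^N\big)^2,\qquad N:=\frac2{2-m}>2 .
\]
Both functions are nondecreasing, and $F(2h)\le2G(h)$.

\begin{lemma}\label{ode}
Assume \eqref{O} and let $C_1>0$. There exists $M$ such that every $h\in\C^2([0,\tau])$ satisfying
\[
\tau\le C_1,\qquad0\le h(0)\le C_1,\qquad h'(0)=0,\qquad 0\le h''\le C_1(h'+G(h))
\]
also satisfies $h+h'\le M$.
\end{lemma}

\begin{proof}
We have $h'\ge0$ and $(e^{-2C_1t}h'^2)'\le2C_1G(h)h'$. Hence $h'^2\le ChG(h)$, and $h'\le C(2+h)\mu((2+h)^N)$. The function $r:=(2+h)^N$ then satisfies $r'\le Cr\mu(r)$, so it is bounded by \eqref{O}.
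\end{proof}

If $f$ is convex, for instance, Lemma \ref{source} only produces nonnegative sources. The next lemma makes the error nonpositive, up to a small remainder.

\begin{lemma}\label{sign}
Assume \eqref{H} and \eqref{O}. Let $c\ge0$, $w\in\C^0(P;L^2(Q))$ and $E\in\C^0(P;L^q(Q))$, with $E=0$ outside $Q_c$. For every $\eps>0$, there exists $k\in\PP$, independent of $\xi$, such that $k=Lk=0$ outside $Q_c$ and $\|(E+\NN_w(k))_+\|_{L^q(Q)}\le\eps$.
\end{lemma}

\begin{proof}
Let $\chi_1\ge0$ be a smooth function whose zero set is the compact set $\Gamma_*$. Let $\chi$ be a positive multiple of $\mathsf d+\chi_1$ with $\chi\le1$ on $\overline\Omega$. In $\overline\Omega$, it vanishes exactly on $\Gamma_*$, where $\nabla\chi\cdot\nabla\phi>0$ by \eqref{phi2}. By compactness, there is $\kappa>0$ such that
\[
2\nabla\chi\cdot\nabla\phi\ge\kappa-C\chi\quad\text{and}\quad|\nabla\phi|^2-\phi_t^2\ge\kappa\qquad\text{in }Q_0 .
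\]
Let $k:=\chi\,h(\phi-c)$, where $h,h',h''\ge0$. For some $C_0>0$ independent of $h$, we have in $Q_c$
\begin{align*}
Lk&=\chi h''(\phi_t^2-|\nabla\phi|^2)+\chi h'L\phi-2h'\nabla\chi\cdot\nabla\phi-h\Delta\chi\\
&\le-\chi(\kappa h''-C_0h')-(\kappa h'-C_0h).
\end{align*}
Let $K:=(C_0+3)/\kappa$ and $n\ge1$. We take $h(\tau)=0$ for $\tau\le0$, and for $\tau\geq0$ a maximally extended solution of
\[
h''=K|h'|+K|h|\mu(2|h|)^2+n\tau,\qquad h(0)=h'(0)=0 .
\]
It exists by the Peano theorem, satisfies $h,h',h''\ge0$ and $h'\ge Kh$, and is global by Lemma \ref{ode}. Since $h''(0)=0$, we have $k\in\C^2(\overline Q)$, and $k\in\PP$ by \eqref{phi1}. In $Q_c$,
\begin{gather*}
Lk\le-3\chi h\mu(2h)^2-n\kappa\chi\,(\phi-c),\\
|f(w+k)|\le F(2|w|)+F(2k)\le F(2|w|)+F(2)+3\chi h\mu(2h)^2 .
\end{gather*}
Therefore
\[
(E+\NN_w(k))_+\le1_{Q_c}\big(|E|+2F(2|w|)+F(2)-n\kappa\chi\,(\phi-c)\big)_+ .
\]
Since $\chi\,(\phi-c)>0$ in $Q_c$, the $L^q(Q)$ norm of the right hand side decreases to $0$ as $n\to\infty$. By Dini's theorem, the convergence is uniform on $P$.
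\end{proof}

\subsection{Approximate removal of an interior error}

We consider the two following situations.
\begin{itemize}
\item[(A)] \eqref{H} and \eqref{O} hold, and $f$ is not the sum of an affine function and a bounded function.
\item[(B)] $d\ge2$, and $f$ has neither an affine majorant nor an affine minorant.
\end{itemize}

\begin{prop}\label{approx}
Assume (A) or (B). Let $w\in\C^0(P;L^2(Q))$ and $E\in\C^0(P;L^q(Q))$, with $E=0$ outside $\Omega\times I$. For every $\eps>0$, there exists $k\in\C^0(P;\PP)$ such that $|E+\NN_w(k)|_*\le\eps$.
\end{prop}

\begin{proof}
\emph{The case $d\ge2$.} For $c\ge0$, let $(\mathcal S_c)$ be the assertion that the conclusion holds for all $w$, all $\eps$, and all $E$ vanishing outside $Q_c$. By \eqref{phi1}, it suffices to prove $(\mathcal S_0)$. For large $c$, the set $Q_c$ is empty and $(\mathcal S_c)$ holds with $k=0$. It remains to show that $(\mathcal S_{c+\delta})$ implies $(\mathcal S_c)$. Let $E$ vanish outside $Q_c$.

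Assume (A). If $f$ had both an affine majorant and an affine minorant, their slopes would be equal, contrary to (A). Replacing $f$ by $-f(-\,\cdot)$ and $(w,E,k)$ by $(-w,-E,-k)$ if necessary, we may assume that $f$ has no affine majorant. Let $k_1$ be given by Lemma \ref{sign}. Let $k_2$ be given by Lemma \ref{source}, applied to $w+k_1$ and to the negative part $g:=(E+\NN_w(k_1))_-\geq0$. Set $E':=Lk_2$.

Assume (B). Let $k_1$ be given by Lemma \ref{source} for $w$ and $g:=E_-$, and $k_2$ by the same lemma for $w+k_1$ and $g:=-E_+$. Set $E':=Lk_1+Lk_2$.

In both situations, $E'\in\C^0(P;L^2(Q))$ vanishes outside $Q_{c+\delta}$, and
\[
|E+\NN_w(k_1+k_2)-E'|_*\le C\eps ,
\]
where $C$ depends only on the constant in $|\cdot|_*\le C\|\cdot\|_{L^q(Q)}$. By $(\mathcal S_{c+\delta})$, there is $k_3$ with $|E'+\NN_{w+k_1+k_2}(k_3)|_*\le\eps$. Then $k:=k_1+k_2+k_3$ satisfies $|E+\NN_w(k)|_*\le(C+1)\eps$, which proves $(\mathcal S_c)$.

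\emph{The case $d=1$.} Here we solve the equation sidewise, as in \cite{Zuazua93,CKL1}. We may assume that $\Omega=(0,\ell)$ and $x_0<0$. After a truncation, which is uniformly small in $L^q(Q)$, we may also assume that $E\in\C^0(P;L^2(Q))$. By \eqref{geom}, the set $Z:=\{(x,t):0\le x\le\ell,\ \dist(t,I)\le x\}$ stays away from $t=0$ and $t=T$. For $B\in L^2(Z)$, extended by zero, let
\[
\mathcal IB(x,t):=\frac12\int_0^x\int_{t-(x-x')}^{t+(x-x')}B(x',t')\,dt'\,dx' .
\]
This function is continuous, is supported in $Z$, vanishes at $x=0$, and satisfies $L\mathcal IB=-B$. Its first derivatives are combinations of integrals of $B$ along characteristics, so $\mathcal I$ is bounded from $L^2(Z)$ to $\PP$.

Choose globally Lipschitz functions $f_n$ with $|f_n(r)|\le2F(|r|)$ and $f_n\to f$ locally uniformly. By Picard iteration, the Volterra equation
\[
k_n=\mathcal I\big(E+f_n(w+k_n)-f_n(w)\big)
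\]
has a unique continuous solution supported in $Z$, and $k_n\in\C^0(P;\PP)$. With $C_1$ independent of $n$ and $\xi$,
\[
\|k_n(x,\cdot)\|_\infty\le h(x):=C_1+C_1\int_0^x(x-x')\,G(\|k_n(x',\cdot)\|_\infty)\,dx' .
\]
Since $0\le h''\le C_1G(h)$, Lemma \ref{ode} bounds $k_n$ in $L^\infty(Q)$, uniformly in $n$ and $\xi$. The functions $F(|w|+C)^q$, $\xi\in P$, are equi-integrable. Hence $E+\NN_w(k_n)=(f-f_n)(w+k_n)-(f-f_n)(w)$ tends to $0$ in $L^q(Q)$, uniformly on $P$.
\end{proof}

\subsection{The fixed point argument}

Let $\check S$ be the backward analogue of $S$, with zero state at $t=T$. We fix $\zeta\in\C^\infty(\R)$ with $\zeta(t)=1$ for $t\le T_1$ and $\zeta(t)=0$ for $t\ge T_2$.

\begin{prop}\label{fix}
Assume (A) or (B). Let $\bar y\in\Y_0$ have initial state $(u_0,u_1)$ and final state $(z_0,z_1)$, and solve $L\bar y=E_0$ in $Q$, $\bar y=\bar v1_{\Gamma_0}$ on $\Sigma$, where $\bar v\in L^2(\Sigma)$ and $E_0\in L^2(Q)$ vanishes outside $\Omega\times I$. Assume that there are $\eps_1,M>0$ such that, whenever $\|z\|_\X\le\eps_1$, every continuous $L^2(\Omega)$-valued solution of
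\begin{equation}\label{apriori}
\begin{aligned}
&u=-Sf(\bar y+z+u)\ \text{ on some }[0,t_1]\subset[0,T_1],\\
\text{or}\quad &u=-\check Sf(\bar y+z+u)\ \text{ on some }[t_2,T]\subset[T_2,T],
\end{aligned}
\end{equation}
satisfies $\|u(t)\|_{L^2(\Omega)}<M$ on that interval. Then $(u_0,u_1)$ can be steered to $(z_0,z_1)$ by a control in $L^2(\Sigma)$.
\end{prop}

\begin{proof}
For $B\in L^q(Q)$, let $u^+:=S(1_{t<T_1}B)$, $u^-:=\check S(1_{t>T_2}B)$ and
\[
\mathcal GB:=\zeta u^++(1-\zeta)u^-,\qquad\mathcal RB:=2\zeta'(u^+-u^-)_t+\zeta''(u^+-u^-).
\]
Then $L\mathcal GB=(1-1_I)B+\mathcal RB$, and $\mathcal RB$ vanishes for $t\notin I$. The operator $\mathcal G$ is bounded from $L^q(Q)$ to $\C^0([0,T];D^{2\sigma})\cap\Y_0$, hence compact with values in $\X$. The operator $\mathcal R$ is bounded from $L^q(Q)$ to $\C^0([0,T];D^{2\sigma-1})$.

\emph{The compact set.} Let $P_2$ be the closure in $\X$ of $\{\K B:|B|_*\le\eps\}$. By Lemma \ref{lemK}(i), it is convex and compact, and we fix $\eps>0$ so that it lies in the ball of radius $\eps_1$. Let $\pi$ be the radial retraction of $L^2(\Omega)$ onto its closed ball of radius $M$, applied at each time. The map
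\[
B(u,z):=-f(\bar y+z+\pi u)
\]
is continuous from $\X\times P_2$ to $L^q(Q)$, with norm at most some $M'$. Let $P_1$ be the closure in $\X$ of $\{\mathcal GB:\|B\|_{L^q(Q)}\le M'\}$. Then $P:=P_1\times P_2$ is convex and compact. Note that $P$ is fixed before any oscillation is introduced.

\emph{The map.} Let $\Pi$ be a spectral projector of $A$ whose rank is finite and so large that $|(1-\Pi)\mathcal RB|_*\le\eps/2$ whenever $\|B\|_{L^q(Q)}\le M'$. We apply Proposition \ref{approx}, with tolerance $\eps/2$, to the following functions of $\xi=(u,z)\in P$:
\[
w:=\bar y+z+u,\qquad E:=E_0+\Pi\mathcal RB(u,z)+1_If(w).
\]
We obtain $k\in\C^0(P;\PP)$ such that
\begin{equation}\label{rho}
\rho:=E_0+\mathcal RB(u,z)+1_If(w)+\NN_w(k)\quad\text{satisfies}\quad|\rho|_*\le\eps .
\end{equation}
Thus $(u,z)\mapsto(\mathcal GB(u,z),-\K\rho)$ is a continuous map from $P$ to itself. By the Schauder theorem, it has a fixed point $(u,z)$.

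\emph{Conclusion.} On $[0,T_1]$, we have $u=-Sf(\bar y+z+\pi u)$. If $\|u(t)\|_{L^2(\Omega)}$ reached $M$ at a first time $t_1\le T_1$, then $u$ would solve \eqref{apriori} on $[0,t_1]$, contradicting the assumption. The same argument applies on $[T_2,T]$. Hence $B(u,z)=-f(w)$ for $t\notin I$, and
\begin{equation}\label{sol}
y:=w+k=\bar y+z+u+k
\end{equation}
satisfies
\[
Ly+f(y)=Lw+f(w)+\NN_w(k)=E_0-\rho+\mathcal RB(u,z)+1_If(w)+\NN_w(k)=0 .
\]
Each of the four terms in \eqref{sol} solves its linear equation in the sense of transposition, with a boundary value in $L^2(\Sigma)$ vanishing outside $\Gamma_0$. The last three have zero initial and final states. So $y$ is the required trajectory.
\end{proof}

\subsection{First part of Theorem \ref{th1}}

If $f$ is the sum of an affine function and a bounded function, the first two items follow from \cite[Theorem 1]{CLM}, as recalled in the introduction. We therefore assume (A). Proposition \ref{hum} and its time reversal provide $\bar y$ as in Proposition \ref{fix}, with $E_0=0$. It remains to check the a priori bound, with $\eps_1=1$. This is an $L^2$ version of the classical global bound for logarithmic nonlinearities \cite{CH,CKL1}.

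Let $\varphi\in L^2(\Omega)$ and $R:=2+\|\varphi\|_{L^2(\Omega)}$. By \eqref{H} and the choice of $N$,
\[
\|f(\varphi)1_{\{|\varphi|\le R^N\}}\|_{L^2(\Omega)}\le CG(\|\varphi\|_{L^2(\Omega)})
\]
and
\[
\int_{\{|\varphi|>R^N\}}|f(\varphi)|^q\le C\int_{\{|\varphi|>R^N\}}|\varphi|^m\le CR^{2-N(2-m)}=C .
\]
The operator $A^{-1/2}\sin(tA^{1/2})$ has norm at most $t$ on $L^2(\Omega)$, and at most $C$ from $L^q(\Omega)$ to $L^2(\Omega)$. If $u$ solves the first equation in \eqref{apriori}, then $w:=\bar y+z+u$ therefore satisfies
\[
\|w(t)\|_{L^2(\Omega)}\le h(t):=C_1+C_1\int_0^t(t-s)\,G(\|w(s)\|_{L^2(\Omega)})\,ds,
\]
with $C_1$ independent of $z$, $u$ and $t_1$. Since $0\le h''\le C_1G(h)$, Lemma \ref{ode} bounds $w$, and hence $u$. The backward equation is treated in the same way, and Proposition \ref{fix} applies. \qed

\subsection{Second part of Theorem \ref{th1}}

For data in $\bV$, we have $(\bar y,\bar v)\in\Y_1\times\mathcal U$. The four terms in \eqref{sol} then belong to $L^\infty(0,T;H^\sigma(\Omega))$, hence to $L^{s}(Q)$ for some $s>2$. Since $\mu(r)=O(r^\eps)$ for all $\eps>0$, the functions $f(w)$, $f(w+k)$ and $B(u,z)$ belong to $L^2(Q)$. It follows that $u=\mathcal GB(u,z)\in\Y_1$, with zero boundary value, and that $\mathcal RB(u,z)\in L^2(Q)$. By \eqref{rho}, $\rho\in L^2(Q)$, so $z=-\K\rho\in\PP$. As $k\in\PP$, we conclude that $y\in\Y_1$ and $y_{|\Sigma}\in\mathcal U$. \qed

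\begin{remark}
The same growth condition suffices for controllability in $\bV$ by $L^2$ controls distributed in $\Omega\cap\mathcal V$, where $\mathcal V$ is any open neighborhood of $\overline{\Gamma_1}$. Choose $\Gamma_0$ satisfying \eqref{geom} with $\overline{\Gamma_0}\subset\mathcal V$, and $\chi\in\C_c^\infty(\mathcal V)$ equal to $1$ on $\Gamma_0$. Let $y$ be the trajectory just constructed. Let $y^+$ and $y^-$ solve $Ly^\pm=0$ with homogeneous Dirichlet conditions, $y^+$ having initial state $(u_0,u_1)$ and $y^-$ final state $(z_0,z_1)$. Then $\widetilde y:=(1-\chi)y+\chi(\zeta y^++(1-\zeta)y^-)$ joins the two states and vanishes on $\Sigma$. Moreover, $L\widetilde y+f(\widetilde y)$ belongs to $L^2(Q)$ and vanishes for $x\notin\mathcal V$.
\end{remark}

\subsection{Third part of Theorem \ref{th1}}

If $|f'(r)|\le C(1+|r|)^{\alpha-1}$, the H\"older inequality gives
\begin{equation}\label{lip}
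\|f(\varphi_1)-f(\varphi_2)\|_{L^q(\Omega)}\le C\big(1+\|\varphi_1\|_{L^2(\Omega)}+\|\varphi_2\|_{L^2(\Omega)}\big)^{\alpha-1}\|\varphi_1-\varphi_2\|_{L^2(\Omega)} .
\end{equation}
Assume that \eqref{O} fails. The function $f(r):=-\int_0^r\mu(|s|)^2ds$ satisfies \eqref{H} and \eqref{lip}, and $\mathcal F(r):=-\int_0^rf\ge r^2\mu(r/2)^2/8$ for $r\ge0$. The solution of $Y'=\sqrt{2\mathcal F(Y)}$, $Y(0)=a>0$, satisfies $Y''+f(Y)=0$ and blows up at a time
\[
T_a\le2\int_a^\infty\frac{dr}{r\mu(r/2)} .
\]
Fix $x_1\in\Omega$, and take $a$ so large that $T_a<T$ and $2T_a<\dist(x_1,\partial\Omega)$. Choose $u_0,u_1\in\C_c^\infty(\Omega)$ equal to $Y(0)$ and $Y'(0)$ for $|x-x_1|\le2T_a$.

Suppose that $y\in\Y_0$ solves \eqref{main}, and let $Z:=\{0<t<T_a,\ |x-x_1|<2T_a-t\}$. By finite speed of propagation for the linear equation, $y-Y=S\big(1_Z(f(Y)-f(y))\big)$ in $Z$. By \eqref{lip} and the Gronwall lemma applied to $\|(1_Z(y-Y))(t)\|_{L^2(\Omega)}$, we get $y=Y$ in $Z$. Hence $\|y(t)\|_{L^2(\Omega)}\to\infty$ as $t\uparrow T_a$, a contradiction. \qed

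\subsection{Proof of Theorem \ref{th2}}

We are in situation (B). Let $y^\pm$ be the linear solutions introduced in the remark above. Since the data are in $\bV$, the function $\bar y:=\zeta y^++(1-\zeta)y^-$ satisfies $L\bar y\in L^2(Q)$, and $L\bar y=0$ for $t\notin I$.

Let $Y=y^+-Sf(Y)$ be the uncontrolled solution on $[0,T/2]$. If $u$ solves the first equation in \eqref{apriori}, then $w:=\bar y+z+u$ satisfies $w-Y=z-S(f(w)-f(Y))$. As long as $\|(w-Y)(t)\|_{L^2(\Omega)}\le1$, estimate \eqref{lip} and the Gronwall lemma bound this norm by $\eps_1e^{CT}$. If $\eps_1e^{CT}<1$, it therefore stays below $1$, and this bounds $u$. The backward equation is treated in the same way, and Proposition \ref{fix} applies.

Finally, $f(r)=|r|^{\alpha-1}r$ has no affine majorant or minorant. It is locally Lipschitz from $H^1_0(\Omega)$ to $L^2(\Omega)$, and conservation of the positive energy makes all uncontrolled solutions with data in $\bV$ global. \qed

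\appendix
\section{Appendix: Proof of Proposition \ref{osc}}\label{app}

The proof has five steps. We select short rays along which $\phi$ increases in both directions, and arrange them in tubes whose tails overlap. We then place a wave on each tube, sum these waves over one cell, and sum over the cells.

\medskip\noindent\textbf{Step 1. Rays and choice of $\delta$.}
Fix $(\bar x,\bar t)\in\overline Q\cap\{\phi\ge0\}$. By \eqref{phi1}, $0<\bar t<T$. We define a length $\varrho>0$, a unit vector $\bar\omega$, neighborhoods $\mathcal O$ of $\bar x$, $\mathcal J$ of $\bar t$ and $\mathcal D$ of $\bar\omega$ in the unit sphere, and rays $\gamma(s;x,\omega)$ for $|s|\le2\varrho$, $x\in\mathcal O\cap\Omega$ and $\omega\in\mathcal D$.

\emph{Straight rays.} Assume $\bar x\notin\Gamma_*$. Since $d\ge2$ and $|\phi_t|<|\nabla\phi|$, there is a unit vector $\bar\omega$ with $\phi_t+\bar\omega\cdot\nabla\phi=0$ at $(\bar x,\bar t)$. We set $\gamma(s;x,\omega):=x+s\omega$, with $\varrho$ and $\mathcal O$ so small that these segments avoid $\Gamma_*$. They may cross $\Gamma_1$.

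\emph{Reflected rays.} Assume $\bar x\in\Gamma_*$. For $b\in\partial\Omega$, let $\mathsf S_b:=\mathrm{Id}-2\nu(b)\otimes\nu(b)$. At $(\bar x,\bar t)$, with $\nabla'$ denoting the tangential gradient, set
\[
\omega':=-\frac{\phi_t}{|\nabla\phi|^2}\nabla'\phi,\qquad\kappa:=\sqrt{1-|\omega'|^2},\qquad\bar\omega:=\omega'+\kappa\nu .
\]
By \eqref{phi2}, we have $\kappa\ge|\partial_\nu\phi|/|\nabla\phi|>0$ and $|\phi_t+\omega'\cdot\nabla\phi|=|\phi_t||\partial_\nu\phi|^2/|\nabla\phi|^2\le\kappa|\partial_\nu\phi|$. Since $\partial_\nu\phi<0$, this gives
\begin{equation}\label{inout}
\phi_t+\bar\omega\cdot\nabla\phi\le0\le\phi_t+\mathsf S_{\bar x}\bar\omega\cdot\nabla\phi\quad\text{at }(\bar x,\bar t).
\end{equation}
As $\bar\omega\cdot\nu>0$, the inverse function theorem provides a neighborhood $\Gamma'$ of $\bar x$ in $\partial\Omega$, as well as $\mathcal D$ and $\varrho$, such that for $\omega\in\mathcal D$ the maps
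\[
(b,\tau)\mapsto b-\tau\omega\qquad\text{and}\qquad(b,\tau)\mapsto b+\tau\mathsf S_b\omega
\]
are $\C^1$ diffeomorphisms from $\Gamma'\times(-4\varrho,4\varrho)$ onto open sets. They send $\{\tau>0\}$ into $\Omega$ and $\{\tau<0\}$ outside $\overline\Omega$. Their differentials and the inverses of these are uniformly bounded, and the bounds persist when $\varrho$ is decreased.

Once $\varrho$ is fixed, we take $\mathcal O$ so small that each $x\in\mathcal O\cap\Omega$ can be written $x=b-s_*\omega$ with $b\in\Gamma'$ and $0<s_*<\varrho$. Here $b$ and $s_*$ are $\C^1$ functions of $(x,\omega)$. We set
\[
\gamma(s;x,\omega):=x+s\omega\ \text{ for }s\le s_*,\qquad\gamma(s;x,\omega):=b+(s-s_*)\mathsf S_b\omega\ \text{ for }s\ge s_* .
\]

We impose two smallness conditions on $\varrho$. First, define the reflected phase by $\theta(b+\tau\mathsf S_b\omega):=\omega\cdot b+\tau$. Since $\mathsf S_b\omega\cdot d(b+\tau\mathsf S_b\omega)=\omega\cdot db+d\tau$, we have $\nabla\theta=\mathsf S_b\omega$. Thus $\theta$ is of class $\C^2$, $|\nabla\theta|=1$, and $\theta=\omega\cdot x$ on $\Gamma'$. We require $4\varrho\sup|\Delta\theta|\le1$ for all $\omega\in\mathcal D$.

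Second, for $X,Z\perp\omega$, let $Y_{X,Z}(s)$ be the derivative of $\gamma(s;\cdot,\cdot)$ at $(x,\omega)$ in the direction $(X,Z)$. On a straight ray, or before the reflection, $Y_{X,Z}(s)=X+sZ$. Denote this directional derivative by a dot. The vector $\dot b=X+s_*Z+\dot s_*\omega$ is tangent to $\partial\Omega$, so $|\dot b|\le C|X+s_*Z|$ and $\dot b=\mathsf S_b\dot b$. Hence $Y_{X,Z}(s)=\mathsf S_b(X+sZ)+(s-s_*)\dot{\mathsf S}_b\omega$ for $s>s_*$, with $|\dot{\mathsf S}_b|\le C|\dot b|$. For $\varrho$ small, we obtain
\begin{equation}\label{jacobi}
|Y_{X,Z}(s)-\mathsf S_b(X+sZ)|\le\tfrac14|X+s_*Z|,\qquad s_*<s\le2\varrho .
\end{equation}

\emph{Choice of $\delta$.} In both cases, we also require $[\bar t-3\varrho,\bar t+3\varrho]\subset(0,T)$ and $\mathcal J\subset(\bar t-\varrho,\bar t+\varrho)$. By \eqref{phi3} and the choice of $\bar\omega$ (see \eqref{inout} in the reflected case), we have $\phi\ge\phi(\bar x,\bar t)+(1-\beta)s^2/2$ along the limiting ray through $(\bar x,\bar t)$. After shrinking $\mathcal O$, $\mathcal J$ and $\mathcal D$, we get
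\begin{equation}\label{gain}
\phi(\gamma(s;x,\omega),t+s)\ge\phi(x,t)+\tfrac14(1-\beta)\varrho^2\qquad\text{for }\varrho\le|s|\le2\varrho,\ t\in\mathcal J .
\end{equation}
Finitely many sets $\mathcal O\times\mathcal J$ cover the compact set $\overline Q\cap\{\phi\ge0\}$. We define $2\delta$ as the smallest of the corresponding numbers $(1-\beta)\varrho^2/4$.

From now on, $c\ge0$ and $j_0$ are fixed. A \emph{cell} is a product $O\times J\subset Q_c$ of an open cube and an open interval such that $\overline O\subset\mathcal O\cap\Omega$ and $J\subset\mathcal J$ for one of the sets of the cover. In Steps 2 to 4, we fix a cell and use the rays attached to that set.

\medskip\noindent\textbf{Step 2. A Besicovitch family of tubes.}
A \emph{tube} is given by a direction $\omega\in\mathcal D$, an open $(d-1)$-dimensional box $\mathcal B\subset O$ transversal to $\omega$, and a length $l\in(0,\varrho)$. Its \emph{core} and its \emph{tail} are
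\[
U:=\{x+s\omega:x\in\mathcal B,\ |s|<l\},\qquad U^\sharp:=\{\gamma(s;x,\omega):x\in\mathcal B,\ l\le|s|\le2\varrho\}.
\]
We require $U\subset O$. For a finite family of tubes, we set $\mathcal M:=\sum_i1_{U_i^\sharp}$.

\begin{lemma}\label{tubes}
For every $\eta\in(0,1)$, there is a finite family of tubes with $l_i<\eta$ and pairwise disjoint cores, such that
\[
\Big|O\setminus\bigcup_iU_i\Big|\le\eta,\qquad\int_{\R^d}\mathcal M^{m/2}\,dx\le4\eta|O| .
\]
\end{lemma}

\begin{proof}
Fix an orthonormal basis of $\bar\omega^\perp\simeq\R^{d-1}$ with first vector $\mathbf e$, and set $\kappa_0:=\eta e^{-2/\eta}$. Consider a closed cube in $O$ with edges parallel to $\bar\omega$ and to this basis, and with side $2\ell$, where $12\ell<\min(\eta,\varrho,\dist(O,\partial\Omega))$. We claim that there are finitely many tubes, with $l_i<\eta$, whose cores are disjoint parallelepipeds filling the fraction $\kappa_0/4$ of the cube, and such that
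\begin{equation}\label{claim}
\int\mathcal M^{m/2}\le4\eta\sum_i|U_i| .
\end{equation}
The claim implies the lemma. Indeed, any open subset of $O$ contains finitely many disjoint cubes of this kind that cover half of its measure. We apply the claim in each of them, remove the closures of the cores, and repeat in the remaining open set. Each round multiplies the remaining measure by at most $1-\kappa_0/8$. The estimates \eqref{claim} add up because $r\mapsto r^{m/2}$ is subadditive.

In the proof of the claim, $C$ may depend on $\eta$ and $\ell$, but not on the parameters $n$ and $w$ introduced below.

\emph{A family of lines in the plane.} For $\tau\in[0,1]$ and $\iota\in\{0,1\}^n$, define the affine functions
\[
\psi_\tau(s):=e^{-2\tau/\eta}\Big(1+\eta+(2\tau-1)\frac s\ell\Big),\qquad h_\iota:=\sum_{i=1}^n\iota_i2^{-i}\psi_{i/n}.
\]
The slopes satisfy $|h_\iota'|\le1/\ell$. For $|s|\le\ell$, the factor in parentheses lies in $[\eta,3]$. Hence $\tau\mapsto\psi_\tau(s)$ is nonincreasing, with values in $[\kappa_0,3]$. If $\iota$ and $\iota'$ first differ at the index $i$, it follows that
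\begin{equation}\label{separate}
|h_\iota(s)-h_{\iota'}(s)|\ge\Big(2^{-i}-\sum_{j=i+1}^n2^{-j}\Big)\psi_{i/n}(s)\ge\kappa_02^{-n},\qquad|s|\le\ell .
\end{equation}
Moreover, $0\le h_\iota\le3$ on $[-\ell,\ell]$.

Now let $(1+2\eta)\ell\le|s|\le6\varrho$. Then $\psi_\tau(s)=0$ for $\tau=\frac12(1-(1+\eta)\ell/s)$, which lies in $[0,\tau^*]$ for some $\tau^*<1$ depending only on $\eta$. Let $i:=\lfloor n\tau\rfloor$. For $j>i$, we have $|\psi_{j/n}(s)|\le C(j-i)/n$. So the digits after the $i$-th contribute at most $C2^{-i}/n$ to $h_\iota(s)$, and the numbers $h_\iota(s)$ lie in $2^i$ intervals of length $C2^{-i}/n$. Consequently,
\begin{equation}\label{compress}
\Big|\bigcup_\iota\big[h_\iota(s)-2^{1-n},h_\iota(s)+2^{1-n}\big]\Big|\le C\Big(\frac1n+2^{i-n}\Big)\le\frac Cn,\qquad(1+2\eta)\ell\le|s|\le6\varrho .
\end{equation}

\emph{The tubes.} Let $w>0$ be small, with $\ell/(2w)$ an integer. Up to a null set, the cube is a disjoint union of thin boxes
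\[
\{x_1+s\bar\omega+wX:|s|<\ell,\ X\in(0,4)^{d-1}\}.
\]
It suffices to treat one of them; all the estimates below are uniform in $x_1$. For each $\iota$, we take the tube defined by
\begin{gather*}
\omega_\iota:=\frac{\bar\omega+wh_\iota'\mathbf e}{|\bar\omega+wh_\iota'\mathbf e|},\qquad l_\iota:=\ell\,|\bar\omega+wh_\iota'\mathbf e|,\\
\mathcal B_\iota:=\{x_1+wX:X\in(0,4)^{d-1},\ 0<X_1-h_\iota(0)<\kappa_02^{-n}\}.
\end{gather*}
For small $w$, we have $\omega_\iota\in\mathcal D$ and $\ell\le l_\iota\le(1+3\eta)\ell$. The core $U_\iota$ is the part of the thin box where $0<X_1-h_\iota(s)<\kappa_02^{-n}$. By \eqref{separate}, the cores are disjoint and fill the fraction $\kappa_0/4$ of the thin box.

We split each tail into a near part, where $l_\iota\le|s|\le(1+3\eta)\ell$, and a far part. Let $\mathcal M_1$ and $\mathcal M_2$ be the corresponding sums of indicator functions. The near parts contain no reflection, and $\mathcal M_1$ takes integer values, so
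\begin{equation}\label{near}
\int\mathcal M_1^{m/2}\le\int\mathcal M_1\le6\eta\ell\sum_\iota|\mathcal B_\iota|=3\eta\sum_\iota|U_\iota| .
\end{equation}
Since $\gamma$ is Lipschitz, we also have $\int\mathcal M_2\le C\sum|\mathcal B_\iota|\le Cw^{d-1}$.

\emph{The far parts overlap.} We show that, for $w$ small depending on $n$,
\begin{equation}\label{far}
|\{\mathcal M_2>0\}|\le Cw^{d-1}/n .
\end{equation}
Let $\gamma_1:=\gamma(\cdot;x_1,\bar\omega)$, and let $b$, $s_*$ and $Y$ refer to this ray. In the reflected case, all our rays reflect at parameters within $Cw$ of $s_*$. The points with such parameters fill a volume $O(w^d)$, which we discard. We cut the remaining range of parameters into $O(1/w)$ intervals of length at most $w$. On one of these, with left endpoint $s$, Taylor's formula gives, uniformly,
\begin{equation}\label{taylor}
\gamma(s+w\tau;x_1+wX,\omega_\iota)=\gamma_1(s)+w\big(\tau\gamma_1'(s)+Y_{X,h_\iota'\mathbf e}(s)\big)+o(w),
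\end{equation}
where $0\le\tau\le1$. There are a unit vector $\mathbf n$ and numbers $a\in[1/2,5/4]$ and $s'$, with $(1+2\eta)\ell\le|s'|\le6\varrho$, such that
\begin{equation}\label{proj}
\mathbf n\cdot\big(\tau\gamma_1'(s)+Y_{X,p\mathbf e}(s)\big)=a(X_1+s'p)\qquad\text{for all }\tau,X,p .
\end{equation}
Indeed, if no reflection has occurred, take $\mathbf n=\mathbf e$, $a=1$ and $s'=s$. After the reflection, take $\mathbf n$ orthogonal to $\mathsf S_b\bar\omega$ and to all $Y_{X,0}(s)$ with $X_1=0$; these are $d-1$ linear conditions. Write $\mathbf n=\mathsf S_b(n_1\mathbf e+n'')$ with $n''\perp\mathbf e,\bar\omega$, choosing the sign so that $n_1\ge0$. By \eqref{jacobi}, $0=\mathbf n\cdot Y_{n'',0}(s)\ge|n''|^2-|n''|/4$. So $|n''|\le1/4$ and $n_1\ge3/4$. Using \eqref{jacobi} again,
\[
a:=\mathbf n\cdot Y_{\mathbf e,0}(s)\in[1/2,5/4],\qquad as':=\mathbf n\cdot Y_{0,\mathbf e}(s)\in[s/2,5s/4].
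\]
Thus $s/3\le s'\le3s$. Since $12\ell<s_*<s\le2\varrho$, the number $s'$ lies in the required range.

If $x_1+wX\in\mathcal B_\iota$, then $X_1+s'h_\iota'$ is within $2^{-n}$ of $h_\iota(s')$. Take $w$ so small that the remainder in \eqref{taylor} is at most $2^{-n-1}w$. By \eqref{proj} and \eqref{compress}, the $\mathbf n$-coordinates of the points \eqref{taylor} lie in a set of measure at most $Cw/n$. These points also lie in a ball of radius $Cw$, so they fill a volume at most $Cw^d/n$. Summing over the intervals gives \eqref{far}.

By the H\"older inequality,
\[
\int\mathcal M_2^{m/2}\le\Big(\int\mathcal M_2\Big)^{m/2}|\{\mathcal M_2>0\}|^{1-m/2}\le Cw^{d-1}n^{m/2-1}.
\]
Recall that $m<2$ and $\sum|U_\iota|=\frac12\kappa_0\ell(4w)^{d-1}$. Choosing first $n$ large and then $w$ small, we make the right hand side at most $\eta\sum|U_\iota|$. Together with \eqref{near}, this proves \eqref{claim}.
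\end{proof}

\noindent\textbf{Step 3. A wave along one tube.}
Fix a tube, a function $\psi\in\C_c^\infty(\mathcal B\times J;[0,1])$, and $\chi\in\C_c^\infty((-2\varrho,2\varrho);[0,1])$ equal to $1$ on $[-\varrho,\varrho]$. We define the incident amplitude $a\in\C^\infty(\overline Q)$ by
\[
a(x+s\omega,t+s):=\psi(x,t)\chi(s),\qquad x\in\mathcal B,
\]
and $a:=0$ elsewhere. In the reflected case, let $\varpi$ be a smooth function uniformly close to $\Delta\theta$ on the reflected rays issued from the support of $\psi$. We define
\[
a^*(\gamma(s;x,\omega),t+s):=\psi(x,t)\chi(s)\exp\Big(-\frac12\int_{s_*}^s\varpi(\gamma(s';x,\omega))\,ds'\Big),\qquad x\in\mathcal B,\ s\ge s_*,
\]
and $a^*:=0$ elsewhere. By Step 1, $a^*\in\C^1(\overline Q)$ and $a^*=a$ on $\Sigma$. In the straight case, we set $a^*:=0$ and omit all the terms containing $\theta$. In both cases, the amplitudes vanish near $t=0$ and $t=T$, and
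\begin{equation}\label{ampl}
0\le a\le1_{U\cup U^\sharp}(x),\qquad0\le a^*\le2\cdot1_{U^\sharp}(x)\qquad\text{in }Q .
\end{equation}

Given $\eps'>0$, we show that $\varpi$ can be chosen so that, for all large $\lambda$, there is $k^\lambda\in\PP+\ii\PP$ with
\begin{equation}\label{wkb}
Lk^\lambda=0\text{ outside }Q_{c+\delta},\qquad\big\|k^\lambda-ae^{\ii\lambda(t-\omega\cdot x)}+a^*e^{\ii\lambda(t-\theta)}\big\|_{L^2(Q)}\le\eps' .
\end{equation}
Let $\Xi$ be a smooth function of $\phi$, equal to $1$ where $\phi\le c+\delta$ and to $0$ where $\phi\ge c+2\delta$. Set $\mathcal T:=2\partial_t+2\nabla\theta\cdot\nabla+\Delta\theta$. By \eqref{gain}, the terms containing $\chi'$ vanish on $Q\cap\{\Xi\ne0\}$. Therefore
\[
\Xi\,(a_t+\omega\cdot\nabla a)=0,\qquad\Xi\,\mathcal Ta^*=\Xi\,(\Delta\theta-\varpi)a^*\qquad\text{in }Q .
\]
Since $a^*-a\in H^1_0(Q)$, the function $a^*$ is a limit in $H^1(Q)$ of smooth functions $\widetilde a$ that equal $a$ on $\Sigma$ and vanish near $t=0$ and $t=T$. Multiplying them by a fixed cut-off function of $x$, equal to $1$ on the support of $a^*$, we may assume that they are supported where $\theta$ is defined. Choosing first $\varpi$ and then $\widetilde a$, we make both $\widetilde a-a^*$ and $R:=\Xi\,\mathcal T\widetilde a$ as small as we wish in $L^2(Q)$. Note that $R_t$ is continuous, because $\theta$ does not depend on $t$.

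The function $\widetilde k^\lambda:=ae^{\ii\lambda(t-\omega\cdot x)}-\widetilde ae^{\ii\lambda(t-\theta)}$ belongs to $\C^2(\overline Q)$ and vanishes on $\Gamma_*\times(0,T)$, so it lies in $\PP+\ii\PP$. Since $|\nabla\theta|=1$,
\[
\Xi\,L\widetilde k^\lambda=-\big(Re^{\ii\lambda(t-\theta)}\big)_t+\Big[e^{\ii\lambda(t-\omega\cdot x)}\,\Xi\,La+e^{\ii\lambda(t-\theta)}(R_t-\Xi\,L\widetilde a)\Big].
\]
By the Riemann--Lebesgue lemma in $t$, the bracket tends weakly to $0$ in $L^2(Q)$. Lemma \ref{lemK} then gives $\limsup_{\lambda\to\infty}\|\K(\Xi\,L\widetilde k^\lambda)\|_\X\le C\|R\|_{L^2(Q)}$. Hence
\[
k^\lambda:=\widetilde k^\lambda-\K(\Xi\,L\widetilde k^\lambda)
\]
satisfies \eqref{wkb}, because $Lk^\lambda=(1-\Xi)L\widetilde k^\lambda$.

\medskip\noindent\textbf{Step 4. Oscillations localized in one cell.}
We show that, for every $\eps>0$, there are a measurable function $\vartheta:O\times J\to\R$ and $k_1,\dots,k_{j_0}\in\PP+\ii\PP$, with $Lk_j=0$ outside $Q_{c+\delta}$, such that
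\begin{equation}\label{cell}
\|k_j-1_{O\times J}e^{\ii j\vartheta}\|_{L^m(Q)}\le\eps\quad(1\le j\le j_0),\qquad\Big|\int_{O\times J}e^{\ii j\vartheta}\Big|\le\eps\quad(j\in\mathbb Z\setminus\{0\}).
\end{equation}
Take the tubes of Lemma \ref{tubes}, numbered $i=1,\dots,i_0$. Since $l_i<\eta$, we can choose $\psi_i$ so close to $1$ in $L^2(\mathcal B_i\times J)$ that
\[
\|1_{U_i}a_i-1_{U_i\times J}\|_{L^2(Q)}^2\le3\eta|U_i| .
\]
Let $k_{(i)}^\lambda$ be the wave of Step 3 on the $i$-th tube, with $\eps':=\eta/i_0$. We give the tubes distinct frequencies $\lambda_i:=i\lambda$, and set
\[
k_j:=\sum_{i=1}^{i_0}k_{(i)}^{j\lambda_i},\qquad\vartheta:=\lambda_i(t-\omega_i\cdot x)\text{ on }U_i\times J,\qquad\vartheta:=\lambda t\text{ on the rest of the cell}.
\]
Integrating in $t$, we see that the integral in \eqref{cell} is at most $2|O|/\lambda$ in modulus.

For large $\lambda$, up to an error at most $\eta$ in $L^2(Q)$, the function $k_j$ equals $\sum_i1_{U_i}a_ie^{\ii j\lambda_i(t-\omega_i\cdot x)}+\sum_ir_i$, where
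\[
r_i:=e^{\ii j\lambda_it}\Big((1-1_{U_i})a_ie^{-\ii j\lambda_i\omega_i\cdot x}-a_i^*e^{-\ii j\lambda_i\theta_i}\Big).
\]
As the cores are disjoint, the first sum differs from $1_{O\times J}e^{\ii j\vartheta}$ by at most $(3\eta|O|+\eta T)^{1/2}$ in $L^2(Q)$. By \eqref{ampl}, $|r_i|\le3\cdot1_{U_i^\sharp}$. For fixed $x$ and $i\ne i'$, the Riemann--Lebesgue lemma gives $\int_0^Tr_i\overline{r_{i'}}\,dt\to0$ as $\lambda\to\infty$. Therefore
\[
\limsup_{\lambda\to\infty}\int_0^T\Big|\sum_ir_i(x,t)\Big|^2dt\le9T\mathcal M(x).
\]
We apply the H\"older inequality in $t$, and then the reverse Fatou lemma in $x$, which is allowed because $|\sum r_i|\le3i_0$. This yields
\[
\limsup_{\lambda\to\infty}\int_Q\Big|\sum_ir_i\Big|^m\le3^mT\int\mathcal M^{m/2}\le4\cdot3^mT\eta|O| .
\]
Choosing first $\eta$ small and then $\lambda$ large, we obtain \eqref{cell}.

\medskip\noindent\textbf{Step 5. Conclusion.}
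For each $n$, choose finitely many disjoint cells $\mathsf C$, of diameter at most $1/n$, which cover $Q_c$ up to a set of measure at most $1/n$. In each of them, Step 4 with $\eps:=|\mathsf C|^{3/2}/n$ provides a phase $\vartheta_{\mathsf C}$ and functions $k_{\mathsf C,j}$. Let $\vartheta_n:=\vartheta_{\mathsf C}$ on $\mathsf C$, and $\vartheta_n:=0$ outside the cells. Denoting by $a_{\mathsf C}$ the mean of $a$ over $\mathsf C$, we define
\[
W_{n,j}a:=\sum_{\mathsf C}a_{\mathsf C}\,k_{\mathsf C,j},\qquad\mathbb E_na:=\sum_{\mathsf C}a_{\mathsf C}1_{\mathsf C}.
\]
Property (i) holds by construction. Since $|a_{\mathsf C}|\le|\mathsf C|^{-1/2}\|a\|_{L^2(Q)}$, estimate \eqref{cell} gives
\[
\|W_{n,j}a-ae^{\ii j\vartheta_n}\|_{L^m(Q)}\le\frac{|Q|}n\|a\|_{L^2(Q)}+C\|\mathbb E_na-a\|_{L^2(Q)} .
\]
The same bound holds for $|\int_{Q_c}ae^{\ii j\vartheta_n}|$, for every $j\ne0$. The operators $\mathbb E_n$ are contractions of $L^2(Q_c)$, and $\mathbb E_na\to a$ for $a\in\C^0_c(Q_c)$. They therefore converge to the identity uniformly on compact sets. This proves (ii) and (iii). \qed

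\end{document}
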